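\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.3in]{geometry}

\newcommand{\calC}{\mathcal C}
\newcommand{\calP}{\mathcal P}
\newcommand{\bfS}{\mathbf S}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

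\title[The Thurston boundary is a Poisson boundary]{The Thurston boundary of the space of stability conditions is a Poisson boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the action of autoequivalences on the Thurston compactification of the space of Bridgeland stability conditions.
Our results cover the derived categories of all projective K3 surfaces and strict Calabi--Yau manifolds, and the 2-Calabi--Yau categories of all connected graphs with at least two vertices.
We prove that a random walk on the autoequivalence group almost surely converges to a boundary point, which is a categorical version of a filling, uniquely ergodic measured lamination.
For every generating measure of finite entropy, the resulting measure space is the Poisson boundary.
This is the categorical counterpart of the Kaimanovich--Masur theorem for mapping class groups.

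We also prove that the compactification has a unique minimal set, and that a generic autoequivalence has north--south dynamics on the whole compactification defined by the spherical objects.
None of the proofs needs a description of the stability manifold.
\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of mapping class groups rests on their action on Thurston's boundary of Teichm\"uller space.
With a similar theory for autoequivalence groups in mind, Bapat, Deopurkar, and Licata~\cite{BDL} used the masses of objects to compactify the space of stability conditions on a triangulated category.

Their compactification has been computed for two categories of rank two~\cite{BDL,BBL}, for curves~\cite{KKO}, and for generic analytic K3 surfaces~\cite{Deo}.
Polishchuk~\cite{Pol} has constructed families of boundary points for abelian surfaces.
In all these cases, the stability conditions in question are known explicitly.
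For a Calabi--Yau threefold, no description of the stability manifold is in sight.

In this paper, we show that the dynamics on the compactification can be understood without such a description.
The main result is Theorem~\ref{thm:main}.
It says that, as a measure space, the boundary defined by masses is the one that probability theory attaches intrinsically to the group.
Theorem~\ref{thm:ns} shows that a generic autoequivalence acts on the compactification as a pseudo-Anosov mapping class acts on Thurston's.

\subsection{The setting}\label{sec:setting}
We work over $\CC$.
Let $\calC$ be the perfect derived category of a proper dg algebra, with Serre functor $[d]$ for some $d\geq2$.
Assume that $\calC$ is classically generated by spherical objects $P_1,\dots,P_r$, distinct up to shift, with $r\geq 2$.
Assume also that the graph joining $j$ to $k$ when $\Hom^\bullet(P_j,P_k)\neq0$ is connected.
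Let $G$ be a countable group of dg autoequivalences that contains a non-zero power of each spherical twist $\sigma_{P_j}$.

Our theorems hold when $(\calC,G)$ satisfies two finiteness conditions (Definition~\ref{def:admissible}).
We verify them whenever $\calC$ is smooth, and for the categories of graphs.
In particular, the theorems hold unconditionally in the following cases.
\begin{enumerate}
\item $\calC=D^b(X)$ and $G=\Aut D^b(X)$, where $X$ is a smooth projective variety of dimension $d\geq2$ with $\omega_X\cong\mathcal O_X$ and $H^j(\mathcal O_X)=0$ for $0<j<d$.
This includes K3 surfaces of every Picard rank.
\item $\calC=\calC_\Gamma$ is the 2-Calabi--Yau category of a finite connected graph $\Gamma$ with at least two vertices and no loops, and $G$ is the image of the Artin--Tits group $B_\Gamma$.
\end{enumerate}

Let $\bfS$ be the set of spherical objects up to isomorphism and shift, and let $\bfS_G\subset\bfS$ be the union of the $G$-orbits of the $P_j$.
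Let $\overline G$ be the image of $G$ in the permutations of $\bfS_G$.
In case (1), the kernel of $G\to\overline G$ is finite modulo shifts.
Put
\[
P=\bigoplus_jP_j,\qquad \hom(x,y)=\sum_n\dim\Hom^n(x,y),\qquad \|g\|=\hom(P,gP).
\]

Let $\Sigma$ be a non-empty $G$-invariant union of components of $\Stab(\calC)$, or of its numerical submanifold, each of complex dimension at least two.
In case (1), such components exist by~\cite{BriK3,Li}.
Let $\overline M$ be the closure of the mass functions $m_\tau$, for $\tau\in\Sigma$, in the projective space of functions on all objects of $\calC$.
This is the largest of the compactifications of~\cite{BDL} at $q=1$.
It maps onto the compactification $\overline M_\bfS\subset\mathbf P^\bfS$ defined by the spherical objects.

\subsection{The results}
Three facts describe the action of a mapping class group on the classical compactification.
\begin{enumerate}
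\item The closure of the set of simple closed curves is the unique minimal set~\cite{FLP}.
\item A random walk converges to a filling, uniquely ergodic lamination, and the hitting measure gives the Poisson boundary~\cite{KM}.
\item Pseudo-Anosov elements have north--south dynamics~\cite{Thu,FLP}, and they are generic~\cite{Mah}.
\end{enumerate}
We prove a categorical form of each.

\subsubsection{The limit set}
Chuang and Lazarev~\cite{CL} observed that masses are rank functions.
We single out a closed class of rank functions, called \emph{currents}, that contains all masses.
Each spherical object $a$ defines a current $i_a$, which agrees with the functional $\overline{\hom}(a,-)$ of~\cite{BDL} where the latter is defined.
Let $\Lambda$ be the closure of the projective classes of the $i_a$, for $a\in\bfS_G$.

\begin{theorem}\label{thm:minimal}
Every point of $\overline M$ is the class of a current.
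The set $\Lambda$ lies in $\overline M$, and is its unique minimal non-empty closed $G$-invariant subset.
\end{theorem}

\subsubsection{Random walks}
Let $\mu$ be a probability measure whose support generates $G$ as a semigroup.
Let $g_n=h_1\cdots h_n$, where the $h_j$ are independent with law $\mu$.

\begin{theorem}\label{thm:main}
Almost surely there is a point $\lambda\in\Lambda$ with the following properties.
\begin{enumerate}
\item For every $\tau\in\Sigma$, the sequence $g_n\tau$ converges to $\lambda$ in $\overline M$.
\item We have $\lambda(x)>0$ for every object $x\neq0$, but $\lambda$ is not the class of a mass $m_\tau$ with $\tau\in\Sigma$.
\item We have $\liminf\lambda(g_nP)=0$, whereas $\liminf\rho(g_nP)/\|g_n\|>0$ for every current $\rho$ that is not a multiple of $\lambda$.
\end{enumerate}
The law $\nu$ of $\lambda$ has no atoms, and is the only $\mu$-stationary Radon probability measure on $\overline M$.
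If the image $\overline\mu$ of $\mu$ in $\overline G$ has finite entropy, then $(\Lambda,\nu)$ is the Poisson boundary of $(\overline G,\overline\mu)$.
\end{theorem}

The last statement means that every bounded $\overline\mu$-harmonic function on $\overline G$ is $g\mapsto\int F\,d(g\nu)$ for a unique $F\in L^\infty(\Lambda,\nu)$.
No moment condition is needed.
Since the objects $g_nP$ approximate $\lambda$, property (3) says that $\lambda$ has positive intersection with every other current.
On a closed surface, this characterises the filling, uniquely ergodic laminations.

\subsubsection{North--south dynamics}
A homeomorphism $g$ has \emph{north--south dynamics} if it fixes two distinct points $\lambda^\pm$, and $g^n\to\lambda^+$ uniformly on compact sets not containing $\lambda^-$.

\begin{theorem}\label{thm:ns}
With probability tending to $1$, the element $g_n$ has north--south dynamics on $\overline M_\bfS$, and both fixed points lie in the image of $\Lambda$.
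\end{theorem}

Theorem~\ref{thm:criterion} gives a deterministic criterion.
Pseudo-Anosov autoequivalences were defined in~\cite{DHKK,FFHKL}, through invariant orbits of stability conditions and through mass growth.
Classifications in the style of Nielsen--Thurston are known for elliptic curves~\cite{KKO}, and for K3 surfaces of Picard rank one by work of Fan--Lai and Wang (see~\cite{Wang}).
Heng, Licata, and Yacobi~\cite{HLY} expect the pseudo-Anosov elements of a finite type Artin--Tits group to have north--south dynamics on the boundary.
Theorem~\ref{thm:ns} establishes this behaviour for generic elements in types $ADE$, and for all other graphs.

\subsection{Comparison with surfaces}
The classical proofs use the structure theory of measured foliations and a continuous intersection pairing.
We have neither, and we do not know whether $\overline M$ is finite-dimensional.
We use instead a norm on currents, whose topology is finer than that of $\overline M$.
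Almost every sample path converges in this norm.

The method has limits.
It does not determine the homeomorphism type of $\overline M$, nor which currents lie in it, and it does not classify all autoequivalences.
It also needs $G$ to contain powers of twists, whereas~\cite{KM} treats all non-elementary subgroups.

\subsection{Barriers}
It is shown in~\cite[Theorem~4.9]{BDL} that powers of the twist in a \emph{semistable} spherical object $a$ drive a mass towards $i_a$.
Related inequalities for Floer cohomology are due to Keating~\cite{Kea}.
We prove an estimate of this kind that holds for every spherical object, uniformly over all currents.
We then show that two spherical objects $a$ and $b$ suffice to generate $\calC$, so that they play the role of a filling pair of curves.
It follows that $\sigma_a^N\sigma_b^N$, for large $N$, sends everything outside one small ball into another small ball.
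We call an occurrence of this element in a product a \emph{barrier} if the neighbouring factors do not cancel it.

A martingale argument in the tradition of Furstenberg and Guivarc'h--Raugi~\cite{GR} produces barriers in random products.
To identify the Poisson boundary, we use Kaimanovich's entropy criterion~\cite{Kai} and the pin-down method of Chawla, Forghani, Frisch, and Tiozzo~\cite{CFFT,CFFT2}.

\subsection{Organisation}
Section~\ref{sec:background} collects background.
Section~\ref{sec:currents} introduces currents and proves the twist estimate.
Section~\ref{sec:barriers} proves Theorem~\ref{thm:minimal} and defines barriers.
Theorem~\ref{thm:main} is proved in Sections~\ref{sec:walks} and~\ref{sec:poisson}, and Theorem~\ref{thm:ns} in Section~\ref{sec:ns}.
Section~\ref{sec:examples} verifies the finiteness conditions for smooth categories and for $\calC_\Gamma$.
Appendix~\ref{sec:appendix} contains a sharper twist estimate, which is needed only in Section~\ref{sec:ns}.

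\section{Background}\label{sec:background}

The category $\calC$ is Krull--Schmidt, and $\hom(x,y)=\hom(y,x)$.
We write $\thick(\cdots)$ for the thick subcategory generated by some objects.

\begin{lemma}\label{lem:almostzero}
Suppose that $\Hom(z,z)=\CC$, and let $w\colon z\to z[d]$.
Then $wf=0$ for every $f\colon y\to z$ that is not a split epimorphism.
Dually, $fw=0$ for every $f\colon z[d]\to y$ that is not a split monomorphism.
\end{lemma}
\begin{proof}
For every $f'\colon z\to y$, the scalar $ff'$ is not invertible, and hence is zero.
So $wf$ pairs trivially with $\Hom(z,y)$ under Serre duality.
The second claim is dual.
\end{proof}

\subsection{Rank functions and complexity}
A \emph{rank function}~\cite{CL} is a non-negative function $\rho$ on isomorphism classes of objects that is invariant under shifts, is additive on direct sums, and satisfies $\rho(y)\leq\rho(x)+\rho(z)$ for each exact triangle $x\to y\to z\to x[1]$.
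The rank of a morphism $f\colon x\to y$ is
\[
\rho(f)=\tfrac12\bigl(\rho(x)+\rho(y)-\rho(\Cone f)\bigr)\geq0 .
\]
It is additive on direct sums, and the octahedral axiom gives $\rho(f'f)\leq\min(\rho(f),\rho(f'))$.

The \emph{complexity} $c(x)$ is the least $n$ such that $x$ is a summand of an object filtered by $n$ shifts of $P$.
It satisfies the triangle inequality, and $c(gx)\leq c(gP)c(x)$ for every autoequivalence $g$ \cite[Proposition~2.2]{DHKK}.
For a real function $f$ on objects, put
\[
|f|=\sup_{x\neq0}\frac{|f(x)|}{c(x)},\qquad (gf)(x)=f(g^{-1}x).
\]
A rank function satisfies $\rho(x)\leq c(x)\rho(P)$, and so $|\rho|=\rho(P)$.

\subsection{Spherical objects}
The twist in a spherical object $a$ fits into exact triangles~\cite{ST}
\begin{equation}\label{eq:triangles}
\Hom^\bullet(a,x)\otimes a\xrightarrow{\ev_x}x\to\sigma_ax,
\qquad
\sigma_a^{-1}x\to x\xrightarrow{\coev_x}\Hom^\bullet(x,a)^*\otimes a .
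\end{equation}
We have $\sigma_aa=a[1-d]$ and $g\sigma_ag^{-1}=\sigma_{ga}$.
We may therefore fix $n_0\geq1$ such that $\sigma_a^{n_0}\in G$ for all $a\in\bfS_G$.
Whenever a power of a twist has to lie in $G$, its exponent is understood to be a multiple of $n_0$.

By~\cite[\S\S2--3]{KYZ}, $\thick(a)$ is equivalent to the derived category of dg modules with finite-dimensional cohomology over $\CC[t]$, where $\deg t=1-d$.
Its indecomposables are the shifts of the modules $a^{(n)}=\CC[t]/t^n$.
Here $a^{(1)}=a$, we have $\Hom(a^{(n)},a^{(n)})=\CC$, and $a^{(n)}$ is spherical only for $n=1$.
For $z\in\thick(a)$, let $\ell(z)$ be the total dimension of the cohomology of the corresponding dg module.
Equivalently, $\ell(z)$ is the least number of shifts of $a$ in a filtration of $z$.

\subsection{Stability conditions}
The mass $m_\tau$ is a rank function; see~\cite{Ike} and~\cite[Proposition~2.14]{CL}.
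We use the following criterion from~\cite[Appendix~A]{BDL}, in which subscripts denote truncation by phase.
Let $x\to y\to z\to x[1]$ be an exact triangle for which the induced map $z_{>\alpha}\to x_{\leq\alpha}[1]$ vanishes for all $\alpha\in\RR$.
Then $m_\tau(y)=m_\tau(x)+m_\tau(z)$.

\begin{lemma}\label{lem:comparable}
For each $\tau\in\Sigma$ there are $\tau'\in\Sigma$ and $R\geq1$ such that $R^{-1}m_\tau\leq m_{\tau'}\leq Rm_\tau$ and $m_{\tau'}$ is not a multiple of $m_\tau$.
\end{lemma}
\begin{proof}
Bridgeland's generalised metric \cite[Proposition~8.1]{Bri} is finite on each component, so any two masses from one component are comparable.
A component of dimension at least two contains a point at which two semistable objects have $\RR$-independent central charges.
The action of the connected group $\widetilde{\mathrm{GL}}{}_2^+(\RR)$ changes the ratio of their masses.
So the masses from this component are not all proportional.
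\end{proof}

\section{The current associated to a stability condition}\label{sec:currents}

\begin{definition}
A \emph{current} is a rank function $\rho$ such that, for every spherical object $a$,
\begin{equation}\label{eq:current}
\rho(z)=\rho(a)\ell(z)\quad\text{for all }z\in\thick(a).
\end{equation}
\end{definition}

Currents form a convex cone that is closed under pointwise limits and under autoequivalences.
Call an object \emph{$a$-free} if it has no non-zero summand in $\thick(a)$.

\begin{proposition}\label{prop:mass}
Every mass $m_\tau$ is a current.
If $y$ is $a$-free, then $\hom(y,-)$ satisfies~\eqref{eq:current} for the object $a$.
\end{proposition}
\begin{proof}
For $n\geq1$, multiplication by $t$ and the projections give a short exact sequence of dg modules, and hence a triangle
\[
a^{(n)}[d-1]\to a^{(n+1)}\oplus a^{(n-1)}[d-1]\to a^{(n)}\xrightarrow{w}a^{(n)}[d].
\]
A rank function that is additive on these triangles satisfies~\eqref{eq:current}, by induction on $n$.

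If $y$ is $a$-free, then $\Hom^\bullet(y,w)=0$ by Lemma~\ref{lem:almostzero}, so $\hom(y,-)$ is additive.
For $m_\tau$, put $z=a^{(n)}$ and fix $\alpha$.
If $z_{>\alpha}\to z$ is not a split epimorphism, its composite with $w$ vanishes.
If it is, then all phases of $z$ exceed $\alpha$, and $(z[d-1])_{\leq\alpha}=0$.
So the criterion for additivity of mass applies.
\end{proof}

\begin{lemma}\label{lem:length}
Let $x$ be $a$-free and $n\geq0$.
The cone $z_n$ of $x\to\sigma_a^nx$ lies in $\thick(a)$, and $\ell(z_n)=n\hom(a,x)$.
\end{lemma}
\begin{proof}
Put $y=\sigma_a^nx$ and $V=\Hom^\bullet(a,y)$.
Then $y$ is $a$-free and $\dim V=\hom(a,x)$.
The octahedral axiom gives a triangle $V\otimes a\to z_n\to z_{n+1}$ whose first map factors through $y$.
By induction, it suffices to show that every composite $a\to y\to a^{(k)}$, of any degree, induces zero on the cohomology of dg modules.

By Proposition~\ref{prop:mass}, $\hom(y,-)$ is additive on the triangle given by the projection $a^{(k+1)}\to a^{(k)}$.
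So $y\to a^{(k)}$ lifts to $a^{(k+1)}$.
On cohomology, the resulting map $a\to a^{(k+1)}$ lands in the kernel of $t$, which projects to zero in $a^{(k)}$.
\end{proof}

Write an object as $x=x'\oplus x''$, with $x'$ being $a$-free and $x''\in\thick(a)$, and set $i_a(x)=\hom(a,x')$.
For $a,b\in\bfS$, we write $i(a,b)=i_a(b)=i_b(a)$.
This equals $\hom(a,b)$ if $a\neq b$, and $0$ if $a=b$.

\begin{proposition}[Twist estimate]\label{prop:twist}
Let $\rho$ be a rank function that satisfies~\eqref{eq:current} for $a$.
For every object $x$ and every $n\in\ZZ$,
\begin{equation}\label{eq:twist}
\bigl|\rho(\sigma_a^nx)-|n|\,\rho(a)\,i_a(x)\bigr|\leq\rho(x).
\end{equation}
Moreover, $i_a$ is a non-zero current.
\end{proposition}
\begin{proof}
If $x\in\thick(a)$, then $\rho(\sigma_a^nx)=\rho(x)$, because $\sigma_a$ preserves $\ell$.
If $x$ is $a$-free, apply Lemma~\ref{lem:length} to $x$ when $n\geq0$ and to $\sigma_a^nx$ when $n<0$, and use the triangle inequality.
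Adding the two cases gives~\eqref{eq:twist}.

Since $P$ generates and the $P_j$ form a connected configuration, some $y=P_j$ has $i(a,y)>0$.
By~\eqref{eq:twist} for $\hom(y,-)$, the function $i_a$ is the pointwise limit of the rank functions $\hom(\sigma_a^{-n}y,-)/(n\,i(a,y))$.
The objects $\sigma_a^{-n}y$ are distinct in $\bfS$, since $\hom(y,\sigma_a^ny)$ is unbounded.
So, for any given spherical object, all but at most one of these functions satisfy~\eqref{eq:current}.
\end{proof}

In particular, if $\rho$ is a current and $i_a(x)>0$, then
\begin{equation}\label{eq:alternative}
\rho(\sigma_a^nx)\to\infty\ \text{ if }\rho(a)>0,
\qquad
\rho(\sigma_a^nx)=\rho(x)\ \text{ if }\rho(a)=0 .
\end{equation}

\subsection{The space of currents}
Let $\calP$ be the set of currents with $|\rho|=1$, with the topology of pointwise convergence.
It is closed in $\prod_x[0,c(x)]$, and hence compact.
For a non-zero current $\rho$ and $a\in\bfS$, put $[\rho]=\rho/|\rho|$ and $[a]=[i_a]$.
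The group $G$ acts continuously on $\calP$ by $\rho\mapsto[g\rho]$, and $gi_a=i_{ga}$.
By Proposition~\ref{prop:mass}, we may regard $\overline M$ as a closed invariant subset of $\calP$.

We also use the complete metric $\dist(\rho,\rho')=\bigl|[\rho]-[\rho']\bigr|$ on $\calP$.
Convergence for $\dist$ implies convergence in $\calP$.
Let $B(a,\eta)$ be the closed ball of radius $\eta$ about $[a]$.
It is a compact subset of $\calP$.

\begin{definition}\label{def:admissible}
The pair $(\calC,G)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] the ratio $c(y)/\hom(P,y)$ is bounded for $y\in\bfS_G$; and
\item[(A2)] for each $L$, only finitely many $g\in\overline G$ satisfy $\|g\|\leq L$.
\end{enumerate}
\end{definition}

We assume admissibility everywhere except in Section~\ref{sec:examples}.
The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to positive multiplicative constants.
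Unless stated otherwise, these depend only on $\calC$, $P$, and $G$.
For $y\in\bfS_G$, for $g,g'\in G$, and for any function $f$, condition (A1) gives
\begin{gather}
|i_y|\asymp\hom(P,y)\asymp c(y),\qquad
\|g\|=\|g^{-1}\|\asymp c(gP)\asymp\max_jc(gP_j),\label{eq:basic1}\\
|gf|\lesssim\|g\|\,|f|,\qquad \|gg'\|\lesssim\|g\|\,\|g'\|.\label{eq:basic2}
\end{gather}
Our base point is the current $\rho_0=\sum_ji_{P_j}$.
Since $\rho_0(y)=|i_y|$ and $i_y(y)=0$, we have
\begin{equation}\label{eq:base}
|g\rho_0|\asymp\|g\|,\qquad \dist(\rho_0,i_y)\gtrsim1\quad\text{for all }y\in\bfS_G.
\end{equation}

\begin{lemma}\label{lem:expand}
There is a constant $K$ with the following property.
Let $a\in\bfS_G$ and $u\in G$, and let $\rho\neq0$ be a current.
Suppose that $|i_{ua}|\geq\eps\|u\|$ and $\rho(a)\geq\eps|\rho|$, and that $\eta=K/(\eps^2|N|)\leq1$.
Then
\[
[u\sigma_a^N\rho]\in B(ua,\eta)
\qquad\text{and}\qquad
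|u\sigma_a^N\rho|\geq\tfrac12\eps^2|N|\,\|u\|\,|\rho| .
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:twist} and~\eqref{eq:basic2}, the difference between $u\sigma_a^N\rho$ and $|N|\rho(a)i_{ua}$ has norm $\lesssim\|u\||\rho|$.
The second function has norm at least $\eps^2|N|\|u\||\rho|$.
\end{proof}

\section{The limit set and barriers}\label{sec:barriers}

\subsection{Minimality}
For an object $x$, let $Z(x)=\{\rho\in\calP\mid\rho(x)=0\}$.

\begin{lemma}\label{lem:generic}
For every finite Radon measure $\theta$ on $\calP$ and every $\eta>0$, there is $b\in\bfS_G$ with $\theta(Z(b))<\eta$.
\end{lemma}
\begin{proof}
Order the generators so that each $P_k$ with $k>1$ has $i(P_j,P_k)>0$ for some $j<k$.
Put $Z_k=Z(P_1\oplus\dots\oplus P_k)$, so that $Z_r=\emptyset$.
We show by induction on $k$ that, for all $\theta$ and all $\eta\in(0,1)$, some $b\in\bfS_G$ has $\theta(Z(b)\setminus Z_k)<\eta$.
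For $k=1$, take $b=P_1$.

For the inductive step, add to $\theta$ a unit mass at $[P_{k+1}]$, which lies outside $Z_k$.
The statement for $k$ then gives $b$ with $\theta(Z(b)\setminus Z_k)<\eta$ and $i(P_{k+1},b)>0$.
Put $b_n=\sigma_{P_{k+1}}^nb$.
By~\eqref{eq:alternative}, the indicator function of $Z(b_n)$ converges pointwise to that of $Z(b)\cap Z(P_{k+1})$.
Hence $\theta(Z(b_n)\setminus Z_{k+1})<\eta$ for large $n$.
\end{proof}

\begin{proposition}[Strong proximality]\label{prop:proximal}
Let $\theta$ be a Radon probability measure on $\calP$, let $a\in\bfS_G$, and let $\eta>0$.
Then $(g\theta)(B(a,\eta))>1-\eta$ for some $g\in G$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:generic} to $\theta$ plus a unit mass at $[a]$.
This gives $b$ with $\theta(Z(b))<\eta$ and $i(a,b)>0$.
By~\eqref{eq:alternative}, we have $(\sigma_b^n\theta)(Z(a))<\eta$ for large $n$.
By~\eqref{eq:twist}, $\dist(\sigma_a^k\rho,i_a)\to0$ for each $\rho\notin Z(a)$.
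So $g=\sigma_a^k\sigma_b^n$ works for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
We have seen that $\overline M\subset\calP$.
Proposition~\ref{prop:proximal}, applied to point masses, shows that every orbit closure in $\calP$ contains the closed invariant set $\Lambda$.
\end{proof}

\subsection{Two generators}

\begin{lemma}\label{lem:recover}
Let $s,x,y\in\bfS$ with $i(s,x)>0$ and $i(s,y)>0$.
Then $s\in\thick(y,\sigma_s^nx)$ for all large $n$.
\end{lemma}
\begin{proof}
Put $x_n=\sigma_s^nx$ and $D=i(s,x)i(s,y)$.
By~\eqref{eq:triangles}, the increment $\hom(y,x_n)-\hom(y,x_{n-1})$ is at most $D$.
It equals $-D$ if all composites $y\to x_n\to s$, of all degrees, vanish.
Since $\hom(y,x_n)\geq nD-\hom(y,x)$ by~\eqref{eq:twist}, this happens for only finitely many $n>0$.

For any other $n>0$, Serre duality extends a non-zero composite to a non-zero composite $s\to y\to x_n\to s$.
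So some non-zero homogeneous $v\in\Hom^\bullet(s,x_n)$ factors through a shift of $y$.
In the Verdier quotient by $\thick(y,x_{n+1})$, the map $\ev_{x_n}$ is an isomorphism, but it vanishes on the summand $v\otimes s$.
Thus $s$ is zero in the quotient.
\end{proof}

\begin{proposition}\label{prop:two}
There are $a,b\in\bfS_G$ with $\thick(a,b)=\calC$ and $i(a,b)>0$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:generic}, applied to unit masses at the $[P_j]$, gives $a\in\bfS_G$ with $i(a,P_j)>0$ for all $j$.
Put $b_0=a$ and $b_k=\sigma_{P_k}^nb_{k-1}$, choosing $n$ large at each step.
By~\eqref{eq:alternative}, we keep $i(b_k,P_j)>0$ for all $j$.
By Lemma~\ref{lem:recover}, $\thick(a,b_k)$ contains $P_k$, and hence also $b_{k-1}$.
So $a$ and $b=b_r$ generate $\calC$.
If $i(a,b)$ were zero, then $\calC$ would be $\thick(a)$ or the orthogonal sum of $\thick(a)$ and $\thick(b)$.
Neither contains a connected configuration of two distinct spherical objects.
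\end{proof}

From now on, $a$ and $b$ denote such a pair.
Since $P\in\thick(a,b)$, there is $\kappa>0$ such that every current satisfies
\begin{equation}\label{eq:kappa}
\rho(a)+\rho(b)\geq2\kappa|\rho| .
\end{equation}

\subsection{Barriers}

\begin{definition}
Let $0<\eps\leq\kappa$.
An \emph{$(\eps,N)$-barrier} in $g\in G$ is a factorisation $g=u\,\sigma_a^N\sigma_b^N\,v$ in $G$ with
\[
|i_{ua}|\geq\eps\|u\|\qquad\text{and}\qquad|i_{v^{-1}b}|\geq\eps\|v\| .
\]
Its \emph{radius} is $\eta=K/(\eps^2|N|)$.
\end{definition}

\begin{lemma}\label{lem:barrier}
Consider a barrier as above, of sufficiently small radius $\eta$.
For a current $\rho\neq0$, put $\tilde\rho=\sigma_b^Nv\rho$.
\begin{enumerate}
\item If $\tilde\rho(a)\geq\eps|\tilde\rho|$, then $[g\rho]\in B(ua,\eta)$ and $|g\rho|\geq\frac12\eps^2|N|\|u\||\tilde\rho|$.
\item If $\tilde\rho(b)\geq\eps|\tilde\rho|$, then $[\rho]\in B(v^{-1}b,\eta)$ and $|\rho|\geq\frac12\eps^2|N|\|v\||\tilde\rho|$.
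\end{enumerate}
At least one of the two hypotheses holds.
The first holds for $\rho=\rho_0$, and the second for $\rho=g^{-1}\rho_0$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:expand} to $g\rho=u\sigma_a^N\tilde\rho$ and to $\rho=v^{-1}\sigma_b^{-N}\tilde\rho$.
One hypothesis holds by~\eqref{eq:kappa}.
For small $\eta$, neither ball contains $[\rho_0]$, by~\eqref{eq:base}.
\end{proof}

\section{Convergence of random walks}\label{sec:walks}

Let $(h_n)_{n\in\ZZ}$ be independent with law $\mu$.
Define $g_n$ for all $n\in\ZZ$ by $g_0=1$ and $g_n=g_{n-1}h_n$.
Then $(g_{-n})_{n\geq0}$ is a random walk for the reflected measure $\check\mu(g)=\mu(g^{-1})$.
It is independent of $(g_n)_{n\geq0}$, and everything we prove for $\mu$ applies to it.

A stationary Radon probability measure $\theta$ on $\calP$ satisfies $\theta\geq\mu^{*n}(g)\,g\theta$ for all $n$ and $g$.
So Proposition~\ref{prop:proximal} gives
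\begin{equation}\label{eq:support}
\theta(B(y,\eta))>0\quad\text{for all }y\in\bfS_G\text{ and }\eta>0 .
\end{equation}

\subsection{Existence of barriers}

\begin{proposition}\label{prop:aligned}
For each $y\in\bfS_G$, almost surely $\inf_{n\geq0}|i_{g_n^{-1}y}|/\|g_n\|>0$.
\end{proposition}
\begin{proof}
Since $\calP$ is compact, it carries a stationary Radon probability measure $\theta$.
For $z\in\bfS_G$, we have $\sum_ji(P_j,z)\asymp c(z)$.
So there is $\eta_0>0$ such that each $z\in\bfS_G$ has an index $j$ with
\begin{equation}\label{eq:star}
\rho(z)\gtrsim c(z)\quad\text{for all }\rho\in B(P_j,\eta_0).
\end{equation}

We first show that $F(z)=\theta(Z(z))$ vanishes on $\bfS_G$.
Suppose that $\alpha=\sup F>0$.
Choose $z_k$ with $F(z_k)\to\alpha$, all having the same index $j$ in~\eqref{eq:star}.
Stationarity gives $F(z)=\sum_g\mu^{*n}(g)F(g^{-1}z)$ for all $n$.
Hence $F(g^{-1}z_k)\to\alpha$ for every $g\in G$.
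By Proposition~\ref{prop:proximal}, some $g\theta$ gives mass greater than $1-\alpha/2$ to $B(P_j,\eta_0)$, which is disjoint from every $Z(z_k)$.
Then $F(g^{-1}z_k)=(g\theta)(Z(z_k))<\alpha/2$, a contradiction.

Now let $p_0=\min_j\theta(B(P_j,\eta_0))$, which is positive by~\eqref{eq:support}.
Suppose that $|i_{g^{-1}y}|\leq\eps\|g\|$.
Choose $z=g^{-1}P_k$ with $c(z)\gtrsim\|g\|$, and let $j$ be its index.
For $\rho\in B(P_j,\eta_0)$, we have
\[
|g\rho|\geq\rho(z)\gtrsim\|g\|,\qquad (g\rho)(y)\leq c(g^{-1}y)\lesssim\eps\|g\| .
\]
So $(g\theta)(A_\eps)\geq p_0$, where $A_\eps=\{\rho\in\calP\mid\rho(y)\leq K'\eps\}$ for a suitable constant $K'$.
The sequence $(g_n\theta)(A_\eps)$ is a non-negative martingale.
By Doob's inequality, the probability that it ever reaches $p_0$ is at most $\theta(A_\eps)/p_0$.
As $\eps\to0$, this tends to $F(y)/p_0=0$.
\end{proof}

\begin{proposition}\label{prop:barriers}
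There is $\eps\in(0,\kappa]$ such that the following holds almost surely.
For each positive multiple $N$ of $n_0$, there are pairs $0\leq k<l$, with $k$ arbitrarily large, such that
\[
g_n=g_k\cdot\sigma_a^N\sigma_b^N\cdot(g_l^{-1}g_n)
\]
is an $(\eps,N)$-barrier for every $n\geq l$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:aligned} for $\check\mu$ and $\mu$, we can choose $\eps$ so that the events
\begin{align*}
E_k^-&=\bigl\{|i_{ua}|\geq\eps\|u\|\text{ for all }u=g_n^{-1}g_k\text{ with }n\leq k\bigr\},\\
E_l^+&=\bigl\{|i_{v^{-1}b}|\geq\eps\|v\|\text{ for all }v=g_l^{-1}g_n\text{ with }n\geq l\bigr\}
\end{align*}
have positive probability.
Given $N$, choose $L\geq1$ with $\mu^{*L}(\sigma_a^N\sigma_b^N)>0$.
The events $E_k^-$, $\{g_k^{-1}g_{k+L}=\sigma_a^N\sigma_b^N\}$, and $E_{k+L}^+$ are independent.
By ergodicity of the shift, they occur together for infinitely many $k\geq0$.
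\end{proof}

We keep this $\eps$ for the rest of the section.
It does not depend on $N$, so the radii of these barriers tend to $0$ as $N\to\infty$.

\subsection{The limiting current}

\begin{proposition}\label{prop:converge}
Almost surely $\|g_n\|\to\infty$, and $[g_n\rho_0]$ converges for $\dist$ to a point $\lambda\in\Lambda$ that satisfies \textup{(1)--(3)} of Theorem~\ref{thm:main}.
\end{proposition}
\begin{proof}
Fix a sample path as in Proposition~\ref{prop:barriers}.
For a barrier of small radius $\eta$ and all $n\geq l$, Lemma~\ref{lem:barrier} gives
\begin{equation}\label{eq:rho0}
[g_n\rho_0]\in B(g_ka,\eta),\qquad
|g_n\rho_0|\geq\tfrac12\eps^2N\|g_k\|\,\bigl|\sigma_a^{-N}g_k^{-1}g_n\rho_0\bigr| .
\end{equation}
By~\eqref{eq:base}, we get $\|g_n\|\gtrsim\eps^2N$ for $n\geq l$, so $\|g_n\|\to\infty$.
Also $[g_n\rho_0]$ is a Cauchy sequence.
Its limit $\lambda$ lies in all the balls $B(g_ka,\eta)$, and hence in $\Lambda$.

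\emph{Property (1).}
Let $m=m_\tau$, and choose $m'=m_{\tau'}$ and $R$ as in Lemma~\ref{lem:comparable}.
Our barriers are also $(\eps',N)$-barriers for $\eps'=\min(\eps,\kappa/R^2)$.
Take $N$ so large that their radius $\eta'$ as such is small, and in particular less than $\frac12\dist(m,m')$.
Let $n\geq l$, and suppose that $\tilde m(a)<\eps'|\tilde m|$.
Then $\tilde m'(a)<\kappa|\tilde m'|$.
By~\eqref{eq:kappa}, case (2) of Lemma~\ref{lem:barrier} applies to both $m$ and $m'$.
This gives $\dist(m,m')\leq2\eta'$, which is false.
So case (1) applies to $m$, and $\dist(g_nm,\lambda)\leq2\eta'$.
Now let $N\to\infty$.

\emph{Property (3).}
Fix $N$, divide the inequality in~\eqref{eq:rho0} by $|g_n\rho_0|$, and let $n\to\infty$.
Using~\eqref{eq:basic2}, we obtain
\[
\lambda(g_kP)=|g_k^{-1}\lambda|\lesssim\frac{\|\sigma_a^N\|}{\eps^2N\|g_k\|}.
\]
Since $k$ can be arbitrarily large, $\liminf\lambda(g_nP)=0$.

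Let $\rho$ be a current that is not a multiple of $\lambda$.
Choose a barrier with $2\eta<\dist(\rho,\lambda)$, so that $[\rho]\notin B(g_ka,\eta)$.
For each $n\geq l$, case (2) of Lemma~\ref{lem:barrier} must then apply to $g_n^{-1}\rho$.
Thus
\[
\rho(g_nP)=|g_n^{-1}\rho|\geq\tfrac12\eps^2N\,\|g_l^{-1}g_n\|\,\bigl|\sigma_a^{-N}g_k^{-1}\rho\bigr| .
\]
The last factor is positive and independent of $n$, and $\|g_l^{-1}g_n\|\gtrsim\|g_n\|/\|g_l\|$.
This proves (3).

\emph{Property (2).}
By (3), every current bounded above by $\lambda$ is a multiple of $\lambda$.
By Lemma~\ref{lem:comparable}, no mass from $\Sigma$ has this property.

For positivity, we may assume that $x$ is indecomposable.
By~\eqref{eq:current}, we may further assume that $x$ is either spherical, or $s$-free for every spherical $s$.
Put $\rho=i_x$ in the first case and $\rho=\hom(x,-)$ in the second.
Then $\rho$ is a current, and $(g_n\rho_0)(x)=\rho(g_nP)$ is a positive integer.
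So $\rho$ is not a multiple of $\lambda$, by the first half of (3).
The second half gives $\lambda(x)=\lim\rho(g_nP)/|g_n\rho_0|>0$.
\end{proof}

The limit $\lambda$ lies in the $\dist$-closure of $\{[y]\mid y\in\bfS_G\}$.
This is a Polish space on which $G$ acts through $\overline G$.
So the law $\nu$ of $\lambda$ is a Radon measure.
Shifting the increments replaces $\lambda$ by $[h_1^{-1}\lambda]$, so $\nu$ is stationary.
Write $\lambda_+=\lambda$, let $\lambda_-=\lim[g_{-n}\rho_0]$, and let $\check\nu$ be the law of $\lambda_-$.

\begin{proposition}\label{prop:unique}
The measure $\nu$ has no atoms, and it is the only stationary Radon probability measure on $\calP$.
\end{proposition}
\begin{proof}
The atoms of maximal weight would form a finite invariant set.
But every orbit closure contains the infinite set $\Lambda$.
So $\nu$ has no atoms, and neither has $\check\nu$.

Fix $\rho\in\calP$ and a large $N$.
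With probability tending to $1$, the element $g_n$ has an $(\eps,N)$-barrier.
Lemma~\ref{lem:barrier} then gives
\[
\dist(g_n\rho,g_n\rho_0)\leq2\eta\qquad\text{or}\qquad\dist(\rho,g_n^{-1}\rho_0)\leq2\eta .
\]
The element $g_n^{-1}$ has the same law as $g_{-n}$.
So the upper limit of the probability of the second event is at most the $\check\nu$-measure of the closed $2\eta$-ball about $\rho$.
This tends to $0$ with $\eta$.
Hence $[g_n\rho]\to\lambda$ in probability.
For a stationary $\theta$ and a continuous $F$, dominated convergence now gives
$\int F\,d\theta=\int\mathbf E\,F([g_n\rho])\,d\theta(\rho)\to\int F\,d\nu$.
\end{proof}

\section{The Poisson boundary}\label{sec:poisson}

We show that the pair $(\lambda_-,\lambda_+)$ gives coordinates that locate $g_n$ in the group, as a Teichm\"uller geodesic does in~\cite{KM}.

\begin{definition}
A pair $(\rho,\rho')$ of non-zero currents is \emph{$\delta$-filling} if $[\rho](y)+[\rho'](y)\geq\delta\,c(y)$ for all $y\in\bfS_G$.
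It is \emph{filling} if it is $\delta$-filling for some $\delta>0$.
\end{definition}

Moving both currents by at most $\eta$ in the metric $\dist$ lowers $\delta$ by at most $2\eta$.
Being filling is invariant under $G$.

\begin{lemma}\label{lem:filling}
Almost surely, $(\lambda_-,\lambda_+)$ is filling.
\end{lemma}
\begin{proof}
By~\eqref{eq:kappa}, we have $i_a(y)+i_b(y)\geq2\kappa|i_y|\gtrsim c(y)$.
So every pair in $B(a,\eta)\times B(b,\eta)$ is filling when $\eta$ is small.
By~\eqref{eq:support} and independence, the event in question has positive probability.
It is invariant under the shift, and so has probability $1$.
\end{proof}

Fix $\delta>0$ and the pair $(\lambda_-,\lambda_+)$.
Call $g\in\overline G$ \emph{good} if $(g^{-1}\lambda_-,g^{-1}\lambda_+)$ is $\delta$-filling, and put
\[
\pi(g)=\bigl(\log\lambda_-(gP),\ \log\lambda_+(gP)\bigr)\in\RR^2 .
\]

\begin{lemma}\label{lem:strip}
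If $g$ and $g'$ are good and $D=\log\|g^{-1}g'\|$, then
\[
\pi(g')-\pi(g)=\pm(D,-D)+O_\delta(1).
\]
Each unit square contains $\pi(g)$ for at most $O_\delta(1)$ good elements $g$.
The constants do not depend on $\lambda_\pm$.
\end{lemma}
\begin{proof}
By~\eqref{eq:basic2}, both coordinates of $\pi(g')-\pi(g)$ have absolute value at most $D+O(1)$.
Apply the filling inequality at $g$ to the objects $g^{-1}g'P_j$, and sum over $j$.
This gives
\[
\frac{\lambda_-(g'P)}{\lambda_-(gP)}+\frac{\lambda_+(g'P)}{\lambda_+(gP)}\gtrsim\delta\,\|g^{-1}g'\| .
\]
So one coordinate is at least $D-O_\delta(1)$.
Exchanging $g$ and $g'$ shows that one coordinate is at most $-D+O_\delta(1)$.
If it is the same coordinate, then $D=O_\delta(1)$.
In either case the first claim follows.
The second follows from the first and (A2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:converge} and~\ref{prop:unique}, only the last assertion remains.
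The points $\lambda_\pm$ depend only on the image of the walk in $\overline G$, where we now work.
We use Kaimanovich's criterion \cite[Theorem~4.6]{Kai}: for a measure of finite entropy, an equivariant quotient of the Poisson boundary, with boundary point $\lambda$, is the whole Poisson boundary if the conditional entropy $H(g_n\mid\lambda)$ is $o(n)$.
By independence, $H(g_n\mid\lambda_+)=H(g_n\mid\lambda_-,\lambda_+)$ for $n\geq0$.

Let $\gamma>0$.
Call the $j$th step \emph{ordinary} if $g_{j-1}$ and $g_j$ are good and $\|h_j\|\leq R$.
By Lemma~\ref{lem:filling} and stationarity, we may choose $\delta$ and $R$ so that each step is ordinary with probability at least $1-\gamma$.
Let $Y_j$ be a fixed symbol $*$ if the step is ordinary, and $Y_j=h_j$ otherwise.
For $g\in\overline G$, the probability that $Y_1=g$ is at most $\min(\overline\mu(g),\gamma)$.
Since $\overline\mu$ has finite entropy, dominated convergence gives $H(Y_1)\to0$ as $\gamma\to0$.

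Consider the steps $1,\dots,n$.
If none is ordinary, then $Y_1,\dots,Y_n$ determine $g_n$.
Otherwise, let the first ordinary step begin at time $t$ and the last one end at time $t'$.
The $Y_j$ determine $g_t$ and $g_{t'}^{-1}g_n$.
Between $t$ and $t'$, each maximal run of non-ordinary steps has good endpoints, and the $Y_j$ determine its total increment.
For each such run, record the sign in Lemma~\ref{lem:strip}.
Given the $Y_j$, these signs have entropy at most $\gamma n\log2$.

An ordinary step changes $\pi$ by $O_R(1)$.
So $\lambda_\pm$, the $Y_j$, and the signs determine $\pi(g_{t'})$ up to an error $O_{\delta,R}(n)$.
Since $g_{t'}$ is good, Lemma~\ref{lem:strip} leaves $O_{\delta,R}(n^2)$ possibilities for it, and hence for $g_n$.
Therefore
\[
H(g_n\mid\lambda_-,\lambda_+)\leq nH(Y_1)+\gamma n\log2+O_{\delta,R}(\log n).
\]
Divide by $n$, let $n\to\infty$, and then let $\gamma\to0$.
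\end{proof}

\section{North--south dynamics}\label{sec:ns}

A sample path contains barriers of arbitrarily small radius, but the powers of a single element need not.
To treat a single element, we must show that twists contract distances.
Let $\calP_\bfS$ be the image of $\calP$ in $\mathbf P^\bfS$, and put $|f|_\bfS=\sup_{x\in\bfS}|f(x)|/c(x)$.
As before, $|gf|_\bfS\lesssim\|g\||f|_\bfS$.
The next result is proved in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:bounded}
Let $s,y\in\bfS_G$ with $i(s,y)\geq\eps|i_y|$.
Let $\rho$ be a current, and put $f=\rho-\frac{\rho(s)}{i(s,y)}\,i_y$.
Then $|\sigma_s^nf|_\bfS\lesssim|f|_\bfS$ for all $n\in\ZZ$, with a constant that depends on $s$ and $\eps$, but not on $n$, $y$, or $\rho$.
\end{proposition}

\begin{theorem}\label{thm:criterion}
For every $\eps>0$ there is $N_1$ with the following property.
If $w\in G$ satisfies $i(b,wa)\geq\eps\|w\|$ and $|N|\geq N_1$, then $g=\sigma_a^N\sigma_b^Nw$ has north--south dynamics on $\calP_\bfS$, with both fixed points in the image of $\Lambda$.
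\end{theorem}
\begin{proof}
In this proof, constants may depend on $a$, $b$, and $\eps$, but not on $w$ or $N$.

Since $c(w^{-1}b)\lesssim\|w\|$, there is a constant $\eta_1>0$ such that every $\rho$ in $B^+=B(a,\eta_1)$ satisfies $\rho(w^{-1}b)\gtrsim\|w\|$.
Hence
\begin{equation}\label{eq:ns1}
|w\rho|\asymp\|w\|,\qquad(w\rho)(b)\gtrsim|w\rho| .
\end{equation}
By~\eqref{eq:twist}, $[\sigma_b^Nw\rho]$ is within $O(1/|N|)$ of $[b]$.
Since $i(a,b)>0$, for large $|N|$ we get
\begin{equation}\label{eq:ns2}
(\sigma_b^Nw\rho)(a)\gtrsim|\sigma_b^Nw\rho| .
\end{equation}
So $[g\rho]$ is within $O(1/|N|)$ of $[a]$, and $gB^+\subset B^+$.

For a current $\rho\neq0$ and $y\in\bfS_G$, put $\Delta(\rho,y)=\inf_{t\in\RR}|\rho-ti_y|_\bfS/|\rho|$.
Suppose that $s\in\{a,b\}$, that $\rho(s)\gtrsim|\rho|$, and that $i(s,y)\gtrsim|i_y|$.
For any $f_t=\rho-ti_y$, the function $f$ of Proposition~\ref{prop:bounded} equals $f_t-\frac{f_t(s)}{i(s,y)}i_y$.
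So $|f|_\bfS\lesssim|f_t|_\bfS$.
Since $|\sigma_s^N\rho|\gtrsim|N||\rho|$, that proposition gives
\[
\Delta(\sigma_s^N\rho,\sigma_s^Ny)\lesssim\Delta(\rho,y)/|N| .
\]
Now let $\rho$ and $[y]$ lie in $B^+$.
By~\eqref{eq:ns1}, $\Delta(w\rho,wy)\lesssim\Delta(\rho,y)$.
By~\eqref{eq:ns1} and~\eqref{eq:ns2}, we may apply the last display first with $s=b$ and then with $s=a$.
For large $|N|$, we obtain $\Delta(g\rho,gy)\leq\frac12\Delta(\rho,y)$.

Thus $\Delta(g^n\rho,g^na)\leq2^{-n}$ on $B^+$.
Evaluating on the $P_j$ to compare normalisations, we get $\bigl|[g^n\rho]-[g^na]\bigr|_\bfS\lesssim2^{-n}$.
So the images in $\calP_\bfS$ of the nested compact sets $g^nB^+$ shrink to a point $\lambda^+$.
It is fixed by $g$, and is the limit of the $[g^na]$.

The element $wg^{-1}w^{-1}=\sigma_b^{-N}\sigma_a^{-N}w^{-1}$ satisfies the same hypothesis with $a$ and $b$ exchanged.
We may assume that $\eta_1$ works for both, and we put $B^-=w^{-1}B(b,\eta_1)$.
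Then the images of the sets $g^{-n}B^-$ shrink to a fixed point $\lambda^-$ in the image of $\Lambda$.
We have $[w\lambda^-](b)\lesssim1/|N|$, whereas $[w\lambda^+](b)\gtrsim1$ by~\eqref{eq:ns1}.
So $\lambda^+\neq\lambda^-$.

Finally, Lemma~\ref{lem:barrier} with $u=v=1$ gives $g(\calP\setminus B^-)\subset B^+$ for large $|N|$.
A compact subset of $\calP_\bfS\setminus\{\lambda^-\}$ misses the image of some $g^{-k}B^-$.
So $g^{k+1+n}$ maps it into the image of $g^nB^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ns}]
Put $k=\lfloor n/2\rfloor$.
By Proposition~\ref{prop:converge} for $\mu$ and $\check\mu$, both $\dist(g_n\rho_0,g_k\rho_0)$ and $\dist(g_n^{-1}\rho_0,h_n^{-1}\cdots h_{k+1}^{-1}\rho_0)$ tend to $0$ in probability.
The two approximations are independent.
So $([g_n^{-1}\rho_0],[g_n\rho_0])$ converges in law, for $\dist$, to $\check\nu\otimes\nu$.

Let $\gamma>0$.
By Lemma~\ref{lem:filling}, there is $\delta>0$ such that this pair is $2\delta$-filling with probability at least $1-\gamma$ for large $n$.
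Take $\eps$ from Proposition~\ref{prop:barriers}, and fix a large $N$.
For large $n$, with probability at least $1-\gamma$, the element $g_n$ has an $(\eps,N)$-barrier $u\sigma_a^N\sigma_b^Nv$.

If both events occur, then $(i_{v^{-1}b},i_{ua})$ is $\delta$-filling, by Lemma~\ref{lem:barrier}.
Evaluating on $ua$ gives
\[
i(b,vua)\geq\delta\,|i_{v^{-1}b}|\,c(ua)\gtrsim\delta\eps^2\|v\|\|u\|\gtrsim\delta\eps^2\|vu\| .
\]
The constant is independent of $N$.
So, if $N$ was chosen large enough, Theorem~\ref{thm:criterion} applies to $u^{-1}g_nu=\sigma_a^N\sigma_b^N(vu)$.
The fixed points lie in the image of $\Lambda$, and hence in the closed invariant subset $\overline M_\bfS$ of $\calP_\bfS$.
\end{proof}

\section{Smooth categories and the categories \texorpdfstring{$\calC_\Gamma$}{of graphs}}\label{sec:examples}

It remains to verify admissibility.
We begin with two standard facts about families of modules (compare~\cite{TV}).

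\begin{lemma}\label{lem:families}
Let $A$ be a proper dg algebra.
\begin{enumerate}
\item For each $L$, there are finitely many affine schemes $\Spec R$ of finite type, each with a perfect $A\otimes R$-module, such that every indecomposable summand of a module filtered by at most $L$ shifts of $A$ is a shift of the fibre at a closed point.
\item Let $R$ be a finitely generated commutative algebra and $\mathcal Y$ a perfect $A\otimes R$-module.
If the fibre $x$ at a closed point $z$ has $\Hom^1(x,x)=0$, then the fibres at all closed points of some Zariski neighbourhood of $z$ are isomorphic to $x$.
\end{enumerate}
Consequently, up to shift, only finitely many of the summands in \textup{(1)} have $\Hom^1(x,x)=0$.
\end{lemma}
\begin{proof}
Pass to a minimal $A_\infty$-model of $A$, which is finite-dimensional.
The filtered modules in (1) are twisted complexes on $\bigoplus A[n_j]$ with strictly triangular differential.
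Such a complex splits across any sufficiently long gap among the $n_j$.
So, up to a common shift, finitely many tuples $(n_j)$ account for all indecomposable summands.
For each tuple, consider the triples consisting of a differential, a closed endomorphism $e$ of degree $0$, and a homotopy from $e^2$ to $e$.
They form an affine scheme of finite type.
The universal $e$ splits in the category of perfect $A\otimes R$-modules, and its image is the required family.

For (2), the complex $\mathbf R\!\Hom(x\otimes R,\mathcal Y)$ is perfect over $R$.
Near $z$, represent it by a finite complex of free modules whose differential vanishes at $z$.
Its term of degree $1$ is zero, so the identity of $x$ lifts to a map $x\otimes R\to\mathcal Y$ near $z$.
The cone is perfect over $R$ and has zero fibre at $z$, so it vanishes near $z$.

The last claim holds because a Noetherian space cannot contain infinitely many disjoint non-empty open sets.
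\end{proof}

\subsection{Smooth categories}

\begin{proposition}\label{prop:smooth}
Let $\calC$ and $G$ be as in Section~\ref{sec:setting}.
If $\calC$ is smooth, then $(\calC,G)$ is admissible.
\end{proposition}
\begin{proof}
Let $A$ be the dg endomorphism algebra of $P$.
The diagonal bimodule is a summand of a bimodule filtered by finitely many shifts of $A\otimes A$.
Tensoring with $x$ gives $c(x)\lesssim\hom(P,x)$ for all $x$, as in~\cite[\S2.3]{DHKK}.
This proves (A1).

The same argument applies to the smooth and proper algebra $A^{\mathrm{op}}\otimes A$.
So the bimodule $K_g$ that represents $g$ has complexity $\lesssim\|g\|$.
It is indecomposable.
Indeed, an idempotent of the diagonal bimodule acts on each $P_j$ by $0$ or $1$, and by the same scalar on all of them, since the configuration is connected.
As $P$ generates, the idempotent is $0$ or $1$.

So the $K_g$ with $\|g\|\leq L$ occur, up to shift, in finitely many families $\mathcal Y$ as in Lemma~\ref{lem:families}(1).
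Suppose that $K_g$ and $K_{g'}$ occur on the same irreducible component, and let $x\in\bfS$.
By Lemma~\ref{lem:families}(2), the fibre of $x\otimes_A\mathcal Y$ is a shift of $gx$ on one dense open subset of this component, and a shift of $g'x$ on another.
Hence $g=g'$ in $\overline G$.
This proves (A2).
\end{proof}

\begin{example}
Let $X$ be as in case (1) of Section~\ref{sec:setting}, with $\mathcal O(1)$ very ample.
The line bundles $\mathcal O,\dots,\mathcal O(d)$ are spherical, form a connected configuration, and generate $D^b(X)$~\cite{Orl}.
Each $K_g$ has
\[
\Hom^1(K_g,K_g)=H^1(\mathcal O_X)\oplus H^0(T_X)=0 ,
\]
where the second summand vanishes by Hodge symmetry, since $T_X\cong\Omega_X^{d-1}$.
By Lemma~\ref{lem:families}, only finitely many autoequivalences up to shift have $\|g\|\leq L$.
Thus $G=\Aut D^b(X)$ is countable, the kernel of $G\to\overline G$ is finite modulo shifts, and Proposition~\ref{prop:smooth} applies.
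\end{example}

\subsection{The categories of graphs}
The category $\calC_\Gamma$ is the perfect derived category of the zigzag algebra of $\Gamma$; see~\cite[\S\S6,\,8]{BDL}.
It has a bounded t-structure whose heart has finite length.
The simple objects are spherical objects $P_j$ indexed by the vertices, and the Euler form is given by the Cartan matrix $Q$ of $\Gamma$.

\begin{proposition}
Let $\Gamma$ be as in case \textup{(2)} of Section~\ref{sec:setting}.
Let $G$ be any subgroup of the image of $B_\Gamma$ that contains a non-zero power of each $\sigma_{P_j}$.
Then $(\calC_\Gamma,G)$ is admissible.
\end{proposition}
\begin{proof}
Let $x$ be spherical, let $E$ be the direct sum of its cohomology objects, and let $\mathbf n=(n_j)$ be the vector of Jordan--H\"older multiplicities of $E$.
Then $c(x)\leq\sum n_j$.
The spectral sequence $\Hom^p(P_j,H^qx)\Rightarrow\Hom^{p+q}(P_j,x)$ is concentrated in the columns $0\leq p\leq2$, so its middle column survives.
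Writing $e_j^p=\dim\Hom^p(P_j,E)$, we get
\begin{equation}\label{eq:euler}
e_j^1\leq\hom(P_j,x),\qquad(Q\mathbf n)_j=e_j^0-e_j^1+e_j^2 .
\end{equation}
We prove (A1) using the trichotomy of~\cite[Theorem~4.3]{Kac}.

\emph{Indefinite type.}
There is a vector $\mathbf u$ with positive entries such that $Q\mathbf u$ has negative entries.
By~\eqref{eq:euler},
\[
\sum_j|(Q\mathbf u)_j|\,n_j=-\sum_ju_j(Q\mathbf n)_j\leq\sum_ju_je_j^1\lesssim\hom(P,x).
\]

\emph{Affine type.}
There is a vector $\mathbf u$ with positive entries and $Q\mathbf u=0$.
So the length $\sum_je_j^2$ of the top of $E$ is $\lesssim\hom(P,x)$.
By the McKay correspondence and Koszul duality, $\calC_\Gamma$ is the derived category of $H$-equivariant coherent sheaves on $\CC^2$ supported at the origin, for a finite group $H\subset\mathrm{SL}_2(\CC)$; see~\cite{HK,BriK}.
An invariant polynomial that vanishes at the origin acts nilpotently on $x$.
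It therefore acts by zero, because $\Hom(x,x)=\CC$.
So $E$ is a module over the coinvariant algebra of $H$, which is finite-dimensional.
The length of $E$ is thus bounded by a constant times the length of its top.

\emph{Finite type.}
The full twist acts as a non-zero shift; see~\cite[\S2.3]{HLY}.
So some product $\sigma_{P_{j_k}}\cdots\sigma_{P_{j_1}}$ acts as $[n]$ with $n\notin\{0,2\}$.
The natural map $x\to x[n]$ then vanishes, and $x[1]$ is a summand of its cone.
By~\eqref{eq:triangles}, the cone is filtered by shifts of the $P_j$, and their number is
\[
\sum_{l=1}^k\hom\bigl(P_{j_l},\sigma_{P_{j_{l-1}}}\cdots\sigma_{P_{j_1}}x\bigr)\lesssim\hom(P,x).
\]

It remains to prove (A2).
By (A1) and Lemma~\ref{lem:families}, a bound on $\|g\|$ leaves finitely many possibilities for the tuple $(gP_j)\in\bfS^r$.
An element that fixes every $P_j$ in $\bfS$ commutes with all the $\sigma_{P_j}$, and so is trivial in $\overline G$.
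\end{proof}

\appendix
\section{Relative twisting of spherical objects}\label{sec:appendix}

Two simple curves that cross an annulus have a relative twisting number, defined up to a bounded error~\cite{MM}.
We prove a categorical version of this fact, and deduce Proposition~\ref{prop:bounded}.

Fix $s\in\bfS$ and put $\sigma=\sigma_s$.
In this appendix, morphisms are homogeneous of arbitrary degree.
For $x\in\bfS$ with $i(s,x)>0$, put $x_n=\sigma^nx$ and $V_x=\Hom^\bullet(s,x)$.
Serre duality identifies $\Hom^\bullet(x,s)$ with $V_x^*$.
For two such objects $x$ and $y$, composition defines maps
\[
\alpha_{y,x}\colon V_y^*\otimes V_x\to\Hom^\bullet(y,x),\qquad
\beta_{y,x}\colon\Hom^\bullet(y,x)\to\Hom(V_y,V_x)=V_y^*\otimes V_x .
\]
Up to signs, $\alpha_{y,x}$ is dual to $\beta_{x,y}$.
Write $y\succeq x$ if $\beta_{y,x}$ is surjective.
This relation is preserved by applying $\sigma$ to both objects.

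Apply $\Hom^\bullet(-,s)$ to the triangle $V_x\otimes s\to x\to x_1\to V_x\otimes s[1]$.
The space $\Hom^\bullet(x,s)$ maps isomorphically onto $V_x^*\otimes\Hom^d(s,s)$.
So the components of $x_1\to V_x\otimes s[1]$ form a basis of $\Hom^\bullet(x_1,s)$, which identifies $V_{x_1}$ with $V_x$ up to shift.
With these identifications, applying $\Hom^\bullet(y,-)$ to the same triangle for $x_n$ gives
\begin{equation}\label{eq:exact}
\operatorname{im}\beta_{y,x_{n+1}}=\ker\alpha_{y,x_n}.
\end{equation}

\begin{lemma}\label{lem:window}
If $y$ is not one of the $x_n$, then there is $k\in\ZZ$ with $x_{k-2}\succeq y\succeq x_{k+2}$.
\end{lemma}
\begin{proof}
Let $r_n$ be the rank of $\beta_{y,x_n}$, and put $D=i(s,x)i(s,y)$.
By~\eqref{eq:exact},
\[
\hom(y,x_n)-\hom(y,x_{n-1})=2r_n-D .
\]
So~\eqref{eq:twist} forces $r_n=0$ for $n\ll0$ and $r_n=D$ for $n\gg0$.
Let $k$ be least with $r_k\neq0$.
Then $\alpha_{y,x_{k-2}}$ is injective, and so $x_{k-2}\succeq y$.

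Since $r_k\neq0$, there are $f\colon y\to x_k$ and $e\colon x_k\to s$ with $w=ef\neq0$.
For any $v\colon s\to x_k$, the endomorphism $ve$ of $x_k$ is not invertible, so it lies in $\Hom^d(x_k,x_k)$.
By Lemma~\ref{lem:almostzero}, $vw=(ve)f=0$.
Thus $w\otimes V_{x_k}\subset\ker\alpha_{y,x_k}$.
By~\eqref{eq:exact}, the image of $\beta_{y,x_{k+1}}$ contains $w\otimes V_{x_{k+1}}$.

Choose $u\in V_y$ that pairs to $1$ with $w$.
Then every $v\colon s\to x_{k+1}$ can be written as $f'u$ with $f'\colon y\to x_{k+1}$.
For any $w'\colon y\to s$, the endomorphism $uw'$ lies in $\Hom^d(y,y)$.
So $vw'=f'(uw')=0$, again by Lemma~\ref{lem:almostzero}.
Hence $\alpha_{y,x_{k+1}}=0$, and~\eqref{eq:exact} gives $y\succeq x_{k+2}$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\rho$ be a current.
Suppose that $x=y$, or that $y\succeq x$ and $n\geq0$, or that $x\succeq y$ and $n\leq0$.
Then
\[
0\leq\rho(x)+|n|\,i(s,x)\rho(s)-\rho(x_n)\leq2\rho(y)\,\frac{i(s,x)}{i(s,y)} .
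\]
\end{lemma}
\begin{proof}
Let $n\geq0$.
By the definition of the rank of a morphism, the middle expression equals $2\sum_{j=0}^{n-1}\rho(\ev_{x_j})$.
So it is non-negative, and for $x=y$ it is at most $2\rho(y)$ by~\eqref{eq:twist}.
It now suffices to prove that $y\succeq x$ implies
\[
i(s,y)\,\rho(\ev_x)\leq i(s,x)\,\rho(\ev_y),
\]
and to apply this to each pair $y_j\succeq x_j$.

Choose homogeneous bases $(v_j)$ of $V_x$ and $(u_l)$ of $V_y$.
There are maps $f_{jl}\colon y\to x$ with $f_{jl}u_l=v_j$ and $f_{jl}u_{l'}=0$ for $l'\neq l$.
They assemble into a map $V_x\otimes y\to V_y\otimes x$ of degree zero.
Its composite with $V_x\otimes\ev_y$ is $V_y\otimes\ev_x$, up to an isomorphism of the source.
The inequality follows, since the rank of a composite is at most the rank of either factor.

For $n\leq0$, use the same argument with the coevaluation maps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
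Let $x\in\bfS$.
We must show that $|f(\sigma^nx)|\lesssim|f|_\bfS\,c(x)$.
If $i(s,x)=0$, then $\sigma^nx=x$ in $\bfS$, and there is nothing to prove.

Otherwise, put $J=\{k\}$ if $y=x_k$ for some $k$, and put $J=\{k-2,\dots,k+2\}$ with $k$ as in Lemma~\ref{lem:window} if not.
Let $j(n)$ be the point of $J$ nearest to $n$.
By Lemma~\ref{lem:linear}, every current $\rho$ satisfies
\begin{equation}\label{eq:V}
\bigl|\rho(x_n)-\rho(x_{j(n)})-|n-j(n)|\,i(s,x)\rho(s)\bigr|\leq2\rho(y)\,\frac{i(s,x)}{i(s,y)} .
\end{equation}
For the current $i_y$, the right side is zero.
Since $f(s)=0$ and $f(y)=\rho(y)$, subtracting gives
\[
|f(x_n)|\leq|f|_\bfS\Bigl(c(x_{j(n)})+2c(y)\,\frac{i(s,x)}{i(s,y)}\Bigr).
\]
The second term in the bracket is $\lesssim c(x)$, because $c(y)\lesssim i(s,y)$ and $i(s,x)\leq|i_s|c(x)$.

For the first term, apply~\eqref{eq:V} to $i_y$ with $n=0$.
This gives
\[
|j(0)|\,i(s,x)\,i(s,y)\leq i(y,x)\leq|i_y|\,c(x).
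\]
Hence $|j|\,i(s,x)\leq(\eps^{-1}+4|i_s|)\,c(x)$ for all $j\in J$.
Finally,~\eqref{eq:triangles} gives $c(x_j)\leq c(x)+|j|\,i(s,x)\,c(s)\lesssim c(x)$.
\end{proof}

\end{document}
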